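\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\mypar}[1]{\bigskip\noindent{\bf #1.}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\enc}{\mathsf{Enc}}
\newcommand{\dec}{\mathsf{Dec}}
\newcommand{\adv}{\mathsf{Adv}}
\newcommand{\midp}{\mathsf{mid}}
\newcommand{\Sh}{R_{\mathrm{Sh}}}
\newcommand{\GV}{R_{\mathrm{GV}}}
\newcommand{\Ham}{R_{\mathrm{adv}}}
\newcommand{\BE}{R_{\mathrm{BE}}}
\newcommand{\Cavg}{C^{\mathrm{avg}}}
\newcommand{\Cmax}{C^{\max}}
\newcommand{\Kavg}{C^{\mathrm{avg}}_{\mathrm{causal}}}
\newcommand{\Kmax}{C^{\max}_{\mathrm{causal}}}

\begin{document}

\title{The Computational Threshold of Adversarial Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
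We ask how much computation an adversary needs in order to do more damage than random noise. The adversary erases or flips at most a $p$ fraction of the $n$ bits of a codeword, and it is computed by a circuit of size $2^{\sigma n}$. Sender and receiver share no randomness. Let $\delta=p$ for erasures and $\delta=2p$ for bit flips, and assume $0<\delta<1/2$. We prove the following.
\begin{itemize}
\item For uniformly random messages, the capacity equals the Shannon capacity if $\sigma<1-H(\delta)$ and is strictly smaller if $\sigma>1-H(\delta)$. The threshold is thus \emph{exactly the Gilbert--Varshamov bound}. This is unconditional, and the analogous statement holds over every alphabet, including those over which codes are known to beat that bound.
\item For \emph{causal} erasure channels we determine the capacity for every $\sigma\ne1-2p$. For random messages it is $1-p$ when $\sigma<1-2p$, and $1-2p$ otherwise. For worst-case messages it is $1-p-\sigma$ when $\sigma<\min\{p,1-2p\}$, and $1-2p$ otherwise. The same formulas hold for one-pass channels with $\sigma n$ bits of memory.
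\item Without causality, the capacity for worst-case messages is the Shannon capacity minus $\sigma$ throughout an explicit range of $\sigma$, for both erasures and bit flips.
\end{itemize}
The main tool is a structural fact: in any code that approaches Shannon capacity, pairs of codewords within distance $\delta n$ are, to first order in the exponent, at least as frequent as in a random code.
\end{abstract}

\section{Introduction}

If a $p$ fraction of the transmitted bits is erased at random, one can communicate at rate $\Sh=1-p$. If the bits are flipped, the rate is $\Sh=1-H(p)$. When an unrestricted adversary chooses the positions, the problem becomes that of packing words at relative distance $\delta$, where $\delta=p$ for erasures and $\delta=2p$ for flips. The optimal rate $\Ham$ of such a packing is smaller than $\Sh$, and its value is unknown. The best lower bound is the Gilbert--Varshamov (GV) bound $\GV=1-H(\delta)$.

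There are two standard ways to weaken the adversary. The first is \emph{causality}: each bit must be corrupted or passed on before the next is seen. Bassily and Smith~\cite{BS} introduced causal erasure channels and proved that their capacity is at most $1-2p$. Chen, Jaggi and Langberg~\cite{CJL} showed that this is tight. The second is a bound on \emph{computation}, proposed by Lipton~\cite{Lip} and studied without shared randomness by Guruswami and Smith~\cite{GS}. For bit flips with $p<1/4$, channels of polynomial size cost nothing: the capacity is still $\Sh$~\cite{SS22}.

So as the adversary's resources grow, Shannon's rate must at some point become unattainable. We locate this point. We consider channels computed by circuits of size $2^{\sigma n}$, a class that interpolates between computationally simple channels ($\sigma\to0$) and all channels ($\sigma>1$). We write $\Cavg(p,\sigma)$ for the capacity when the message is uniformly random, and $\Cmax(p,\sigma)$ when the message is arbitrary and known to the channel. A subscript marks the restriction to causal channels. Throughout the introduction, $0<\delta<1/2$.

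\mypar{Our Results} Theorems~\ref{thm:gv}--\ref{thm:lower}, together with~\cite{CJL}, give the following.
\begin{enumerate}
\item \emph{The threshold is the GV bound.} For erasures and for bit flips,
\[
\Cavg(p,\sigma)=\Sh\ \text{ if }\sigma<\GV,\qquad
\Cavg(p,\sigma)<\Sh\ \text{ if }\sigma>\GV .
\]
Moreover, $\Cavg(p,\sigma)=\Ham$ if $\sigma>\Ham$. The $q$-ary versions hold for every $q$.

\item \emph{The capacity of causal erasures under every resource bound.}
\[
\Kavg(p,\sigma)=\begin{cases}1-p,&\sigma<1-2p,\\ 1-2p,&\sigma>1-2p,\end{cases}
\qquad
\Kmax(p,\sigma)=\begin{cases}1-p-\sigma,&\sigma<\min\{p,1-2p\},\\ 1-2p,&\sigma\ge p\text{ or }\sigma>1-2p.\end{cases}
\]
These are also the capacities of one-pass erasure channels with $\sigma n$ bits of memory.

\item \emph{The price of worst-case messages.} Let $\BE=1-H\big(\frac12(1-\sqrt{1-2\delta})\big)$ be the Bassalygo--Elias bound. For erasures and for bit flips,
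\[
\Cmax(p,\sigma)=\Sh-\sigma\qquad\text{if }\sigma<\min\{\GV,\ \Sh-\BE\}.
\]
\end{enumerate}
We point out some consequences.
\begin{itemize}
\item The GV bound is the exact answer to a question about all codes, whether or not it is the optimal packing rate. Over large alphabets it is known not to be that rate for some $\delta$~\cite{TVZ}, and it is still the threshold. If the binary GV bound is tight, then $\Cavg$ falls from $\Sh$ to $\GV$ in a single step.
\item Causality raises the threshold for erasures from $1-H(p)$ to $1-2p$. Against random messages, a causal adversary gains nothing from its first $(1-2p)n$ bits of memory, and slightly more memory is as good as an unlimited amount.
\item For worst-case messages and small $\sigma$, each bit of the adversary's memory costs exactly one message bit. For $p>1/3$ the function $\Kmax(p,\cdot)$ is discontinuous: it drops from $p$ to $1-2p$.
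\end{itemize}

Our codes are random, and we make no claim about efficient encoding or decoding. We do not determine $\Cavg$ for $\GV\le\sigma\le\Ham$, an interval that is a single point if the GV bound is tight. We also leave open $\Cmax$ for $\sigma\le\Ham$ outside the stated range, the causal threshold point itself, and causal bit flips.

\mypar{Previous Work} Guruswami and Smith~\cite{GS} constructed list-decodable codes of rate approaching $1-H(p)$ for polynomial-size channels, and showed that unique decoding is impossible for $p>1/4$. Kopparty, Shaltiel and Silbak~\cite{KSS} and Shaltiel and Silbak~\cite{SS21} gave explicit codes of this rate for one-pass channels with space $n^{\Omega(1)}$, in the second case with unique decoding. Unique decoding for polynomial-size circuits is due to~\cite{SS22}. Without the efficiency requirement, such arguments extend to size $2^{\alpha n}$ for a small $\alpha$ that depends on the gap to capacity. We know of no earlier work that finds the correct exponent or proves a converse matching it.

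Other work limits what the adversary \emph{knows} about the codeword. This includes Langberg's partially oblivious channels~\cite{Lan}, myopic channels~\cite{DJL}, and channels with computationally bounded observations~\cite{RWL}. Our adversary sees the whole codeword or, in the causal case, the whole past.

Linear programming shows that a large code has at least a binomial number of pairs at \emph{some} distance in a given range~\cite{KL,ABL}. We need the binomial count at a \emph{prescribed} radius, and this is false for any code that beats the GV bound.

\mypar{Techniques} All of our attacks store a table of codewords, select one that is close to the transmitted word, and output a word midway between the two. Lemma~\ref{lem:attack} shows that a table of size $T$ suffices when close pairs have density $1/T$ in every large part of the code. The difficulty is that a small circuit cannot consult the decoder, so the selection has to be made symmetric between the true and the false codeword. We arrange this with a fixed-point weighting.

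The main step is Lemma~\ref{lem:density}, which bounds that density from below. The noisy output of a good code is close in relative entropy to a product distribution~\cite{HV,SV}. We add further noise, transport the result back to the output distribution using Marton's inequality~\cite{Mar}, and read off a second codeword. We then show that the two codewords have the joint statistics that they would have in a random code, and that their mutual information is at most about $\GV n$.

The causal attack is the wait-and-push strategy of~\cite{DJLS,BS}, restricted to likely prefixes. Theorem~\ref{thm:max} uses rejection sampling as in~\cite{HJMR}, together with the posterior-sampling form of the Bassalygo--Elias argument (see~\cite{AG}). The lower bound uses a union bound over channels, as in~\cite{Lan}, and the notion of an \emph{evasive} code from~\cite{SS21,SS22}. The sharp exponent comes from treating separately the few codewords that a given channel hits often.

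\section{System Model}\label{sec:model}

The alphabet is $\Sigma=\mathbb{Z}_q$. Logarithms, entropies and relative entropies are to base $q$, and $H_q$ is the $q$-ary entropy function. For $x\in\Sigma^n$, let $B(x)$ be the set of words obtained by corrupting at most $pn$ positions of $x$. In the \emph{erasure} model a corrupted symbol becomes $\wedge$. In the \emph{error} model it becomes another symbol. Put
\[
(\delta,\Sh(p))=\begin{cases}(p,\ 1-p)&\text{for erasures,}\\ (2p,\ 1-H_q(p))&\text{for errors,}\end{cases}
\qquad \GV=1-H_q(\delta).
\]
We assume $0<\delta<1-1/q$ and write $\Sh=\Sh(p)$. Then $0<\GV<\Sh$. Every received word lies in $B(x)$ for at most $q^{(1-\Sh)n}$ words $x$.

Call $x$ and $x'$ \emph{confusable}, written $x\sim x'$, if $B(x)\cap B(x')\neq\emptyset$. In particular $x\sim x$. Confusable words satisfy $d_H(x,x')\le\delta n$, and words with $d_H(x,x')\le\delta n-2$ are confusable. For $x\sim x'$ we define a word
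\[
\midp(x,x')=\midp(x',x)\in B(x)\cap B(x').
\]
For erasures, erase the positions where $x$ and $x'$ differ. For errors, follow the lexicographically smaller word on the first half of these positions and the other word on the rest. Both $\sim$ and $\midp$ have polynomial-size circuits. Let $A_n$ be the largest size of a set with no two distinct confusable words, and let $\Ham=\limsup_n\frac1n\log A_n$.

A \emph{channel} is a map $\adv$ with $\adv(x)\in B(x)$ for all $x$. Its \emph{size} is the size of the smallest Boolean circuit of fan-in two that computes it. It is \emph{causal} if its $i$th output depends only on $x_1,\dots,x_i$. A binary \emph{one-pass channel with $s$ bits of memory} has at most $2^s$ states. At step $i$ it computes its $i$th output and its next state from $i$, $x_i$ and its current state. We will often describe an attack as a distribution over channels. Some channel in the support then does at least as well, so randomized channels need no separate treatment.

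A \emph{code} of rate $R$ consists of a message set $\mU$ with $|\mU|\ge q^{Rn}$, a randomized encoder $\enc:\mU\to\Sigma^n$, and a decoder $\dec$. We write $U$ for a uniform message and $X=\enc(U)$. The \emph{average error} and \emph{maximum error} against a class of channels are
\[
\max_{\adv}\ \pr\big(\dec(\adv(X))\ne U\big)
\qquad\text{and}\qquad
\max_{u\in\mU}\max_{\adv}\ \pr\big(\dec(\adv(\enc(u)))\ne u\big).
\]
For $\sigma>0$, the capacities $\Cavg(p,\sigma)\ge\Cmax(p,\sigma)$ are the suprema of the rates of code sequences with $n\to\infty$ whose average or maximum error against channels of size at most $q^{\sigma n}$ tends to zero. The capacities $\Kavg$ and $\Kmax$ are defined in the same way for causal channels. We allow subsequences of lengths, to match the definition of $\Ham$. The codes of Section~\ref{sec:lower} exist for all large $n$.

Let $W_p$ be the memoryless channel that corrupts each symbol with probability $p$, using a uniform wrong symbol in the error model. Let $\pi_p$ be its single-letter output distribution on a uniform input. Since $D(W_p(\cdot|a)\,\|\,\pi_p)=\Sh(p)$ for all $a\in\Sigma$, the output $V$ of $W_p$ on any random word $X$ satisfies
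\begin{equation}\label{eq:golden}
D(P_V\,\|\,\pi_p^n)=n\Sh(p)-I(X;V).
\end{equation}
We use two simple facts repeatedly.
\begin{itemize}
\item[(F1)] If the average error against channels of size $q^{\sigma n}$ vanishes, then so does the average error on $W_{p_0}$, for every $p_0<p$. Indeed, up to probability $o(1)$, this channel is a mixture of channels that apply a fixed erasure pattern or add a fixed error vector of weight at most $pn$.
\item[(F2)] Let $w$ be a symmetric measure on pairs $((u,x),(u',x'))$ with $u\ne u'$ and $x\sim x'$. Then at least half of its mass has $\dec(\midp(x,x'))\ne u$, because the decoder is wrong on at least one ordering of each pair.
\end{itemize}

\section{Upper Bounds}\label{sec:upper}

\subsection{The Gilbert--Varshamov threshold}

\begin{theorem}\label{thm:gv}
For every $q\ge2$, in both the erasure and the error model:
\begin{enumerate}
\item[(i)] if $\sigma>\GV$, then $\Cavg(p,\sigma)<\Sh$;
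\item[(ii)] if $\sigma>\Ham$, then $\Cavg(p,\sigma)=\Cmax(p,\sigma)=\Ham$.
\end{enumerate}
\end{theorem}

The channel scans a stored list of codewords, stops at the first entry that is confusable with its input, and outputs their midpoint. The first lemma says when a short list is enough. The second supplies its hypothesis for codes near Shannon capacity.

\begin{lemma}\label{lem:attack}
Let $P$ be the law of $(U,X)$ for some code, and let $T$ be a positive integer. Suppose that every $E\subseteq\mU\times\Sigma^n$ with $P(E)\ge1/2$ satisfies
\[
(P\times P)\big\{((u,x),(u',x'))\in E\times E:\ x\sim x'\big\}\ \ge\ 1/T .
\]
Then some channel of size $T\cdot\mathrm{poly}(n)$ causes average error at least $\frac18-\frac{T}{2|\mU|}$.
\end{lemma}

\begin{lemma}\label{lem:density}
For every $\eta>0$ there is an $\epsilon>0$ such that the following holds for all large $n$. Let $X$ be any random word whose output $V$ under $W_p$ satisfies $D(P_V\|\pi_p^n)\le\epsilon n$. Then two independent copies of $X$ are confusable with probability at least $q^{-(\GV+\eta)n}$.
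\end{lemma}

Both lemmas are proved in Appendix~\ref{app:upper}.

\paragraph{Proof of Theorem~\ref{thm:gv}.}
(i) Choose $\sigma'$ with $\GV<\sigma'<\min\{\sigma,\Sh\}$. Put $\eta=(\sigma'-\GV)/2$ and $T=\lceil q^{\sigma'n}\rceil$. Take $\epsilon$ from Lemma~\ref{lem:density}, and decrease it so that $\epsilon<\Sh-\sigma'$. Suppose that codes of rate $R=\Sh-\epsilon/2$ have vanishing average error. Choose $p_0<p$ with $\Sh(p_0)<\Sh+\epsilon/4$.

Condition $(U,X)$ on any event $E$ of probability at least $1/2$. Every message now has probability at most $2/|\mU|$, and by (F1) the error on $W_{p_0}$ is still $o(1)$, uniformly in $E$. By Fano's inequality, the output $V_0$ of $W_{p_0}$ satisfies
\[
I(X;V_0)\ge I(U;V_0)\ge Rn-o(n).
\]
By \eqref{eq:golden}, $D(P_{V_0}\|\pi_{p_0}^n)\le\epsilon n$ for large $n$. The channel $W_p$ is $W_{p_0}$ followed by further noise, and this noise maps $\pi_{p_0}$ to $\pi_p$. So the same bound holds for $W_p$.

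Lemma~\ref{lem:density} now shows that the confusable pairs in $E\times E$ have measure at least $\frac14q^{-(\GV+\eta)n}\ge1/T$. By Lemma~\ref{lem:attack}, a channel of size $T\cdot\mathrm{poly}(n)\le q^{\sigma n}$ causes error at least $1/8-o(1)$, since $R>\sigma'$. This is a contradiction. Hence $\Cavg(p,\sigma)\le\Sh-\epsilon/2$.

(ii) Zero-error codes give $\Cmax\ge\Ham$. For the converse, we claim that two independent samples from any distribution $\mu$ on $\Sigma^n$ are confusable with probability at least $1/A_n$. This is the Motzkin--Straus argument~\cite{MS}. The form $\sum_{x\sim x'}\mu(x)\mu(x')$ changes linearly when mass is moved between two confusable words. So it has a minimizer whose support contains no two distinct confusable words, and there its value is $\sum_x\mu(x)^2\ge1/A_n$.

Lemma~\ref{lem:attack} therefore applies to every code with $T=4A_n$. If $R$ and $\sigma$ both exceed $\Ham$, it gives error at least $1/8-o(1)$. \qed

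\subsection{Worst-case messages}

A channel that knows the message needs a table only for the encoder's private randomness. Moreover, it can ignore whatever part of that randomness does not survive random noise. The part that does survive uses up rate.

\begin{theorem}\label{thm:max}
For $q=2$, in both models and for every $\sigma>0$, we have $\Cmax(p,\sigma)\le\max\{\Sh-\sigma,\ \BE\}$.
\end{theorem}

We use the following standard estimate, whose proof is also in Appendix~\ref{app:upper}.

\begin{lemma}\label{lem:likely}
Suppose that the uniform message $U$ can be decoded from a random variable $V$ with error probability $e$. Then for every distribution $\pi$ and every $\lambda>0$,
\[
\pr\big(P_{V|U}(V|U)\le\lambda|\mU|\,\pi(V)\big)\le e+\lambda .
\]
\end{lemma}

\paragraph{Proof of Theorem~\ref{thm:max}.}
Suppose that codes of rate $R>\max\{\Sh-\sigma,\BE\}$ have vanishing maximum error. Choose $p_0<p$ and $0<\sigma'<\sigma$ with $\Sh(p_0)-R<\sigma'$. Put $T=\lceil2^{\sigma'n}\rceil$. The number $J=\frac12(1-\sqrt{1-2\delta})$ solves $2J(1-J)=\delta$ and exceeds $\delta/2$. So we can choose $\rho\in(\delta/2,J)$ with $R>1-H(\rho)$.

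\emph{An ideal experiment.} Write $W=W_{p_0}$ and let $V$ be the output of $W$ on $X$. Since $\rho>\delta/2$, further noise turns $V$ into a word $Y$ that is the output of a binary symmetric channel with crossover probability $\rho$ on $X$. (In the erasure model, first replace erasures by random bits.) Draw $(U',X')$ independently from the conditional law of $(U,X)$ given $Y$. The two pairs are exchangeable.

The strong converse~\cite{Wol} gives $\pr(U'=U)=o(1)$. Put $e_i=\pr(X_i\ne Y_i\mid Y)$, so that $\E e_i=\rho$. By concavity,
\[
\E\, d_H(X,X')=\sum_i\E\,[2e_i(1-e_i)]\le2\rho(1-\rho)n .
\]
As $2\rho(1-\rho)<\delta$, Markov's inequality shows that $\pr(X\sim X')$ is bounded away from zero. By (F2), there is a constant $c>0$ such that, for large $n$,
\begin{equation}\label{eq:ideal}
\pr\big(X\sim X'\text{ and }\dec(\midp(X,X'))\ne U\big)\ge c .
\end{equation}

By the law of large numbers, $\frac1n\log\big(W(V|X)/\pi_{p_0}^n(V)\big)\to\Sh(p_0)$ in probability. By (F1) and Lemma~\ref{lem:likely} with $\lambda=1/n$, we have $P_{V|U}(V|U)>2^{Rn}\pi_{p_0}^n(V)/n$ with probability $1-o(1)$. Together these give
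\begin{equation}\label{eq:ratio}
W(V|X)\le T\,P_{V|U}(V|U)\qquad\text{with probability }1-o(1).
\end{equation}

\emph{The channel for message $u$.} It stores $T$ independent triples $(v_j,t_j,x'_j)$. Here $v_j$ is drawn from $P_{V|U}(\cdot|u)$, the number $t_j$ is uniform in $(0,1)$, and $x'_j$ is drawn from the ideal law of $X'$ given $V=v_j$. On input $x$, the channel finds the first $j$ with
\[
W(v_j|x)\ge t_jT\,P_{V|U}(v_j|u).
\]
It outputs $\midp(x,x'_j)$ if there is such a $j$ and $x\sim x'_j$. Otherwise it outputs $x$. Each test depends only on the number of unerased positions in which $v_j$ and $x$ differ, so the size is $T\cdot\mathrm{poly}(n)$.

A single entry equals $v$ and passes the test with probability $\mu(v)=\min\{P_{V|U}(v|u),W(v|x)/T\}$. These numbers sum to at most $1/T$. The first passing entry is therefore $v$ with probability at least
\[
\mu(v)\sum_{j=0}^{T-1}(1-1/T)^j\ \ge\ T\mu(v)/2 .
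\]
This equals $W(v|x)/2$ whenever the inequality in \eqref{eq:ratio} holds. Averaging over $u$ and using \eqref{eq:ideal}, the error is at least $c/2-o(1)$, a contradiction. \qed

\subsection{Causal erasures}

\begin{theorem}\label{thm:causal}
For binary erasures, $\Kavg(p,\sigma)\le1-2p$ if $\sigma>1-2p$, and $\Kmax(p,\sigma)\le\max\{1-p-\sigma,\ 1-2p\}$ for every $\sigma>0$. Both bounds also hold for one-pass channels with $\sigma n$ bits of memory.
\end{theorem}

\paragraph{Proof of Theorem~\ref{thm:causal}.}
Consider codes of rate $R>1-2p$. Choose $0<\gamma<p$ with $1-2p+\gamma<R$. Let $t=\lceil(1-2p+\gamma)n\rceil$, and let $Y$ consist of the first $t$ bits of $X$. Draw $(U',X')$ independently from the law of $(U,X)$ given $Y$. Since $Y$ takes at most $2^t$ values,
\[
\pr(U'=U)\le\sum_y\max_u\pr(U=u,Y=y)\le2^t/|\mU|=o(1).
\]
The words $X$ and $X'$ share their first $t$ bits and are conditionally i.i.d. Hence $\E\,d_H(X,X')\le(n-t)/2\le(p-\gamma/2)n$, and Markov's inequality gives $\pr(X\sim X')\ge\gamma/(2p)$.

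The channel stores, for each possible prefix $y$, one sample $x'(y)$ from the law of $X$ given $Y=y$. It lets the first $t$ bits pass. It then erases each bit that differs from $x'(y)$, for as long as its budget lasts. If $x\sim x'(y)$, the output is $\midp(x,x'(y))$. By (F2), the average error is at least $\gamma/(4p)-o(1)$.

This channel is causal and has size $2^t\mathrm{poly}(n)$. As a one-pass channel, it needs to remember only $y$ and the number of erasures so far. If $\sigma>1-2p$, we can also require $1-2p+\gamma<\sigma$, which proves the first bound.

For the second bound, suppose in addition that $R>1-p-\sigma'$ for some $0<\sigma'<\sigma$, and that the maximum error vanishes. Erasing the last $\lfloor pn\rfloor$ bits is an admissible attack. So $U$ can be decoded from the first $n'=n-\lfloor pn\rfloor\ge t$ bits of $X$. Apply Lemma~\ref{lem:likely} to these bits, with $\pi$ uniform and $\lambda=1/n$. With probability $1-o(1)$, their conditional probability given $U$ exceeds $2^{Rn-n'}/n\ge2^{-\sigma'n}$. The same is then true of the shorter prefix $Y$. Thus, with probability $1-o(1)$, we have $Y\in\mathcal{T}_U$, where
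\[
\mathcal{T}_u=\{y:\ P_{Y|U}(y|u)\ge2^{-\sigma'n}\},\qquad|\mathcal{T}_u|\le2^{\sigma'n}.
\]
The channel for message $u$ runs the attack above on prefixes in $\mathcal{T}_u$ and does nothing on other prefixes. It has size $2^{\sigma'n}\mathrm{poly}(n)$. As a one-pass channel it keeps its position in the prefix tree of $\mathcal{T}_u$, or a failure state, together with the erasure count. This takes $\sigma'n+O(\log n)$ bits. Averaged over $u$, its error is still at least $\gamma/(4p)-o(1)$, a contradiction. \qed

\section{Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(i)] For every $q\ge2$ and in both models, if $\sigma<\GV$, then $\Cavg(p,\sigma)=\Sh$ and $\Cmax(p,\sigma)\ge\Sh-\sigma$.
\item[(ii)] For binary erasures, if $\sigma<1-2p$, then $\Kavg(p,\sigma)=1-p$ and $\Kmax(p,\sigma)\ge1-p-\sigma$. The same holds for one-pass channels with $\sigma n$ bits of memory.
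\end{enumerate}
Below these rates the error is exponentially small, and the codes for average error are deterministic.
\end{theorem}

We treat the two parts together. In part (i), let $\Theta=\GV$. In part (ii), let $\Theta=1-2p$ and let ``channel'' mean causal channel. In both cases $\Theta<\Sh$. We say that a channel \emph{hits} the word $z$ on input $x$ if $\adv(x)\in B(z)$.

The quantity $\Theta$ enters through a covering statement. It holds for channels of any size and for arbitrary sets of targets.

\begin{lemma}\label{lem:cover}
For every $\gamma\in(0,\Theta)$ there is a $c>0$ with the following property. If $F\subseteq\Sigma^n$ and $|F|\le q^{(\Theta-\gamma)n}$, then on a uniform input every channel hits a member of $F$ with probability at most $q^{-cn}$.
\end{lemma}

Fix $\gamma>0$ with $\sigma+3\gamma<\Theta$. Let $\mathcal{A}$ be the bounded class of channels under consideration. Each of its members has a description of $q^{\sigma n}\mathrm{poly}(n)$ bits, so for large $n$,
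\begin{equation}\label{eq:count}
\log_2|\mathcal{A}|\le q^{(\sigma+\gamma/4)n}.
\end{equation}
Let $k=\lfloor(\Sh-\gamma)n\rfloor$, and choose words $z_i\in\Sigma^n$, for $i\in\Sigma^k$, independently and uniformly. For small $\gamma$ there are far too many of them to apply Lemma~\ref{lem:cover} directly. The next lemma shows that a channel in $\mathcal{A}$ nevertheless cannot find them. Put $\epsilon_n=q^{-\gamma n/2}+q^{-cn}$, with $c$ from Lemma~\ref{lem:cover}.

\begin{lemma}\label{lem:evasive}
With probability $1-o(1)$ over the words $z_i$, every channel in $\mathcal{A}$ hits some $z_i$ on at most an $\epsilon_n$ fraction of all inputs.
\end{lemma}

These lemmas are proved in Appendix~\ref{app:lower}. We use the Chernoff bound in the following form: if $Z$ is a sum of independent variables in $[0,1]$ and $t\ge6\,\E Z$, then $\pr(Z\ge t)\le2^{-t}$.

\paragraph{Proof of Theorem~\ref{thm:lower}.}
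Shannon's converse and (F1) bound all the capacities by $\Sh$. (The channels in (F1) are causal and use no memory.) It remains to construct the codes.

Let $k_0=\lceil(\sigma+2\gamma)n\rceil$. Let $\mathcal{I}$ consist of the subsets of $\Sigma^k$ obtained by fixing either the first $k-k_0$ digits or a single digit. There are at most $q^k+qk$ such sets, and for large $n$ each has size at least $q^{k_0}$.

Fix $I\in\mathcal{I}$ and $\adv\in\mathcal{A}$, and condition on the words $z_j$ with $j\notin I$. Let $\mathcal{B}$ be the set of inputs on which $\adv$ hits one of these words. The words $z_i$ with $i\in I$ are still independent and uniform. If $\mathcal{B}$ has density at most $\epsilon_n$, then the probability that at least $6\epsilon_n|I|$ of them lie in $\mathcal{B}$ is at most
\[
2^{-6\epsilon_n|I|}\le2^{-q^{(\sigma+3\gamma/2)n}} .
\]
By \eqref{eq:count}, we can take a union bound over $I$ and $\adv$. On the event of Lemma~\ref{lem:evasive}, all the sets $\mathcal{B}$ do have density at most $\epsilon_n$. So there is a choice of words with the following property:
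\begin{quote}
$(*)$ For all $I\in\mathcal{I}$ and $\adv\in\mathcal{A}$, there are at most $6\epsilon_n|I|$ indices $i\in I$ such that on input $z_i$ the channel hits some $z_j$ with $j\notin I$.
\end{quote}

For maximum error, the message is the first $k-k_0$ digits of $i$. The encoder chooses the other digits at random and sends $z_i$. On receiving $y$, the decoder finds any $j$ with $y\in B(z_j)$ and outputs its first $k-k_0$ digits. By $(*)$, the error is at most $6\epsilon_n$ for every message and channel. The rate tends to $\Sh-\sigma-3\gamma$.

For average error, the message is all of $i$, and the decoder outputs $j$. If $j\ne i$, they differ in some digit. Applying $(*)$ to the sets that fix a single digit bounds the average error by $6k\epsilon_n$. The rate tends to $\Sh-\gamma$. Letting $\gamma\to0$ completes the proof. \qed

\medskip
The results in the introduction follow by combining Theorem~\ref{thm:lower} with Theorems~\ref{thm:gv}--\ref{thm:causal}. The only further ingredient is the theorem of Chen, Jaggi and Langberg~\cite{CJL}: every rate below $1-2p$ is achievable, with a randomized encoder and vanishing maximum error, against all causal binary channels that erase at most $pn$ bits.

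\appendix

\section{Proofs of Section~\ref{sec:upper}}\label{app:upper}

\subsection{Proof of Lemma~\ref{lem:attack}}

Let $\Omega$ be the support of $P$. For $\omega=(u,x)$ and $\omega'=(u',x')$, write $\omega\sim\omega'$ if $x\sim x'$. By Brouwer's theorem, there is a function $a:\Omega\to[0,1]$ such that
\[
a(\omega)=\frac1{1+\Lambda(\omega)},\qquad\text{where }\Lambda(\omega)=T\sum_{\omega'\sim\omega}P(\omega')a(\omega').
\]
Both $a$ and $\Lambda$ are positive, because $\omega\sim\omega$.

Draw $T$ independent samples from $P$, and keep each sample $\omega'$ with probability $a(\omega')$. The channel stores the codewords of the kept samples in order. On input $x$ it outputs $\midp(x,x')$ for the first stored $x'$ with $x'\sim x$, and it outputs $x$ if there is none. Its size is $T\cdot\mathrm{poly}(n)$.

Suppose that $\omega$ is sent, and write $\Lambda=\Lambda(\omega)$. Each sample is kept and confusable with $\omega$ with probability $\Lambda/T$. So a given $\omega'\sim\omega$ is selected with probability
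\[
P(\omega')a(\omega')\,\frac{1-(1-\Lambda/T)^T}{\Lambda/T}
\ \ge\ TP(\omega')a(\omega')\,\frac{1-e^{-\Lambda}}{\Lambda}
\ \ge\ TP(\omega')a(\omega')a(\omega),
\]
where the last step uses $e^{-\Lambda}\le1/(1+\Lambda)$. The joint law of the sent and selected pairs therefore dominates the symmetric measure
\[
w(\omega,\omega')=TP(\omega)P(\omega')a(\omega)a(\omega')\,\one[\omega\sim\omega'] .
\]
Its total mass is $|w|=\E_P[a\Lambda]=\E_P[1-a]$.

We claim that $|w|\ge1/4$. Otherwise, Markov's inequality shows that $E=\{a\ge1/2\}$ has $P(E)\ge1/2$. The hypothesis then gives $|w|\ge T\cdot\frac14\cdot\frac1T$, a contradiction.

Pairs with $u=u'$ have $w$-mass at most $T/|\mU|$. Applying (F2) to the remaining pairs gives error at least $\frac12(\frac14-T/|\mU|)$. \qed

\subsection{Proof of Lemma~\ref{lem:density}}

We construct two dependent copies of $X$ that are usually confusable and have mutual information at most about $\GV n$. Write $W=W_p$ and $\pi=\pi_p$.

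\paragraph{The single-letter model.}
Put $\ell(x,y)=W(y|x)/\pi(y)$, so that $\sum_x\ell(x,y)=q$. For $\theta\in(0,1)$, put $\ell_\theta=1-\theta+\theta\ell$ and
\[
Q(x,y,x')=\pi(y)\,\frac{\ell_\theta(x,y)}q\,\frac{\ell(x',y)}q .
\]
Under $Q$, the symbols $x$ and $x'$ are uniform and are conditionally independent given $y$. Their joint law is invariant under permutations of $\Sigma$. They differ with probability $\delta_\theta=\theta\delta_*+(1-\theta)(1-1/q)$, where
\[
\delta_*=p\,(1-1/q)\ \text{ for erasures},\qquad \delta_*=2p-p^2q/(q-1)\ \text{ for errors}.
\]
Hence $I_Q(x;x')=1-H_q(\delta_\theta)$. In both models $\delta_*<\delta<1-1/q$. We can therefore fix $\theta\in(0,1)$ with
\[
\delta_\theta<\delta\qquad\text{and}\qquad 1-H_q(\delta_\theta)\le\GV+\eta/2 .
\]
Below, a quantity is called \emph{small} if it is bounded in absolute value by $f(\epsilon)+g(n)$, where $f(\epsilon)\to0$ as $\epsilon\to0$, $g(n)\to0$ as $n\to\infty$, and $f,g$ depend only on $p,q,\theta$. The \emph{type} of a tuple of words is the empirical distribution of its coordinates.

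\paragraph{The coupling.}
Let $N_1,\dots,N_n$ be independent bits with $\pr(N_i=1)=1-\theta$. Let $Y_i=V_i$ if $N_i=0$, and let $Y_i$ be a fresh sample from $\pi$ if $N_i=1$. Then $Y$ is the output on $X$ of the memoryless channel $\pi(y)\ell_\theta(x,y)$. By data processing, $D(P_Y\|\pi^n)\le\epsilon n$.

Marton's inequality~\cite{Mar} states that a law at relative entropy $D$ (in nats) from a product law on $n$ coordinates can be coupled to it with expected Hamming distance at most $\sqrt{nD/2}$. Applying it to $P_Y$ and $P_V$, we can generate from $Y$ a word $V'$ that has the law of $V$, with $\frac1n\E\,d_H(Y,V')$ small. Finally, draw $X'$ from the conditional law of $X$ given that $V$ takes the value $V'$. Thus
\[
(X,V,N)\ -\ Y\ -\ V'\ -\ X'
\]
is a Markov chain, and $(X',V')$ has the law of $(X,V)$.

\paragraph{Step 1: the type of $(Y,X')$.}
All distances between types are expected $\ell_1$ distances. By Marton's inequality and the law of large numbers, the type of $V'$ is at small distance from $\pi$. Given $X'$, the word $V'$ is an output of $W$. So the type of $(X',V')$ is at small distance from $\tau(x')W(y|x')$, where $\tau$ is the type of $X'$.

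The linear map $\tau\mapsto\tau W$ is injective and sends the uniform distribution to $\pi$. Hence $\tau$ is at small distance from uniform. Replacing $V'$ by $Y$, we find that the type of $(Y,X')$ is at small distance from the $(y,x')$-marginal of $Q$.

\paragraph{Step 2: the type of $(X,Y,X')$.}
We show that, for all symbols $a,b,c$,
\begin{equation}\label{eq:key}
\frac1n\,\E\,\Big|\sum_i\Big(\one[X_i=a]-\frac{\ell_\theta(a,b)}q\Big)\one[Y_i=b,\ X'_i=c]\Big|\quad\text{is small.}
\end{equation}
The idea is to test $X$ through the symbols of $V$ that were overwritten. Let
\[
\psi(x)=\ell_\theta(x,b)\Big(\one[x=a]-\frac{\ell_\theta(a,b)}q\Big),\qquad\text{so that }\sum_x\psi(x)=0 .
\]
Let $\kappa=1-p$ for erasures and $\kappa=1-pq/(q-1)$ for errors. In both cases $\kappa>0$. Define $\varphi=\psi/\kappa$ on $\Sigma$, and $\varphi(\wedge)=0$. Then
\[
\sum_vW(v|x)\varphi(v)=\psi(x)\qquad\text{and}\qquad\sum_v\pi(v)\varphi(v)=0 .
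\]
Consider
\[
\Xi=\sum_iN_i\,\varphi(V_i)\,\one[Y_i=b,\ X'_i=c].
\]

We compare the real law of $(V,N,Y,X')$ with a reference law in which $V$ is drawn from $\pi^n$ and the other variables are generated by the same kernels. The relative entropy between the two laws is $D(P_V\|\pi^n)\le\epsilon n$. Under the reference law, given $(N,Y,X')$, the symbols $V_i$ with $N_i=1$ are independent with law $\pi$. Hoeffding's lemma then gives
\[
\E_{\mathrm{ref}}\,e^{\lambda|\Xi|}\le2e^{\lambda^2\|\varphi\|_\infty^2n/2}\qquad\text{for all }\lambda>0 .
\]
By the variational formula for relative entropy, under the real law,
\[
\lambda\,\E|\Xi|\le\epsilon n\ln q+\ln2+\lambda^2\|\varphi\|_\infty^2n/2 .
\]
Taking $\lambda=\sqrt{\epsilon+1/n}$ shows that $\E|\Xi|/n$ is small.

Under the real law, $X'$ is independent of $(V,N)$ given $(X,Y)$, and the triples $(V_i,N_i,Y_i)$ are independent given $X$. Bayes' rule gives
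\[
\pr(N_i=1\mid X,Y,X')=\frac{1-\theta}{\ell_\theta(X_i,Y_i)} .
\]
Given also that $N_i=1$, the symbol $V_i$ has law $W(\cdot|X_i)$. Therefore
\[
\E[\,\Xi\mid X,Y,X'\,]=(1-\theta)\sum_i\frac{\psi(X_i)}{\ell_\theta(X_i,b)}\,\one[Y_i=b,\ X'_i=c].
\]
This is $1-\theta$ times the sum in \eqref{eq:key}, so Jensen's inequality proves \eqref{eq:key}.

Together with Step~1, this shows that the type of $(X,Y,X')$ is at small distance from $Q$. Since $\delta_\theta<\delta$, Markov's inequality shows that $\pr(X\not\sim X')$ is small.

\paragraph{Step 3: the mutual information.}
Because $X-Y-X'$ is a Markov chain,
\begin{equation}\label{eq:four}
I(X;X')=I(Y;X')-I(Y;X'\mid X)=H(Y)+H(Y\mid X,X')-H(Y\mid X)-H(Y\mid X').
\end{equation}
By Step~2, the law of $(X_i,Y_i,X'_i)$ for a uniformly random $i$ is at small distance from $Q$. Subadditivity, concavity and continuity of entropy give
\[
\tfrac1nH(Y)\le H_Q(y)+\text{small},\qquad\tfrac1nH(Y\mid X,X')\le H_Q(y\mid x,x')+\text{small}.
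\]
The channels from $X$ to $Y$ and from $X'$ to $V'$ are memoryless, and the rows of each are permutations of one another. Hence
\[
H(Y\mid X)=nH_Q(y\mid x),\qquad H(V'\mid X')=nH_Q(y\mid x').
\]
Fano's inequality, applied to each coordinate, shows that $\frac1nH(V'\mid Y)$ is small. So
\[
\tfrac1nH(Y\mid X')\ge\tfrac1nH(V'\mid X')-\tfrac1nH(V'\mid Y)\ge H_Q(y\mid x')-\text{small}.
\]
Identity \eqref{eq:four} also holds for $Q$. Substituting the four estimates gives
\[
\tfrac1nI(X;X')\le I_Q(x;x')+\text{small}\le\GV+\eta/2+\text{small}.
\]

\paragraph{Conclusion.}
Let $s=\pr(X\sim X')$ in our coupling, and let $s_0$ be the same probability for independent copies. Data processing for relative entropy gives $I(X;X')\ge s\log(1/s_0)-1$. Since $1-s$ is small, it follows that $\log(1/s_0)\le(\GV+\eta)n$ once $\epsilon$ is small enough and $n$ is large enough. \qed

\subsection{Proof of Lemma~\ref{lem:likely}}

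The probability that the event occurs and the decoder is correct is a sum over $v$, with $u=\dec(v)$, of terms $P_{V|U}(v|u)/|\mU|\le\lambda\pi(v)$. It is therefore at most $\lambda$. The decoder is wrong with probability $e$. \qed

\section{Proofs of Section~\ref{sec:lower}}\label{app:lower}

\subsection{Proof of Lemma~\ref{lem:cover}}

\emph{Unrestricted channels.} If a channel hits $z$ on input $x$, then $d_H(x,z)\le\delta n$. For fixed $z$ and uniform $x$, this has probability at most $q^{-\GV n}$. A union bound over $F$ gives the claim with $c=\gamma$.

\emph{Causal binary erasure channels.} Let $e_i$ be the number of erasures among the first $i$ outputs. Let $M_i$ be the number of members of $F$ that agree with all unerased outputs among the first $i$. Put $a=\gamma/2$ and
\[
\Phi_i=M_i^a\,4^{-ae_i}.
\]
Condition on the first $i-1$ input bits, and suppose $M_{i-1}>0$. By causality, the channel's next action is determined by the set of values of the $i$th bit that it would erase. That bit is uniform. Let $\beta$ be the fraction of the $M_{i-1}$ surviving words whose $i$th bit is $0$. The conditional expectation of $\Phi_i/\Phi_{i-1}$ is
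\begin{itemize}
\item $\frac12(\beta^a+(1-\beta)^a)\le2^{-a}$, if neither value is erased;
\item at most $\frac12(1+4^{-a})$, if exactly one value is erased;
\item $4^{-a}$, if both values are erased.
\end{itemize}
Each of these is at most $\frac12(1+4^{-a})=2^{-a}\cosh(a\ln2)\le2^{-a+a^2}$. Hence $\E\Phi_n\le|F|^a2^{(-a+a^2)n}$.

If the channel hits a member of $F$, then $M_n\ge1$ and $e_n\le pn$, so $\Phi_n\ge2^{-2apn}$. By Markov's inequality, this has probability at most
\[
2^{a(1-2p-\gamma)n}\cdot2^{(-a+a^2)n}\cdot2^{2apn}=2^{-\gamma^2n/4}.
\]
This proves the claim with $c=\gamma^2/4$. \qed

\subsection{Proof of Lemma~\ref{lem:evasive}}

Let $L=\lceil2/\gamma\rceil$. A fixed received word lies in $B(z_i)$ for $L$ or more indices $i$ with probability at most $(q^kq^{-\Sh n})^L\le q^{-2n}$. There are at most $(q+1)^n$ received words. So with probability $1-o(1)$, every received word lies in fewer than $L$ of the sets $B(z_i)$.

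For $\adv\in\mathcal{A}$, let $h(z)$ be the fraction of inputs on which $\adv$ hits $z$. Call $z$ \emph{heavy} if $h(z)>h_0=q^{-(\sigma+\gamma)n}$, and \emph{light} otherwise. This classification depends on the channel but not on the code.

\emph{Light codewords.} For uniform $z$ we have $\E h(z)\le q^{-\Sh n}$. The variables $h(z_i)\one[z_i\text{ is light}]/h_0$ are independent and lie in $[0,1]$, and their sum has mean at most $q^{-\gamma n}/h_0$. By the Chernoff bound, for large $n$,
\[
\pr\Big(\sum_{i:\ z_i\text{ light}}h(z_i)\ge q^{-\gamma n/2}\Big)\le2^{-q^{-\gamma n/2}/h_0}=2^{-q^{(\sigma+\gamma/2)n}} .
\]
By \eqref{eq:count}, with probability $1-o(1)$ every channel in $\mathcal{A}$ hits its light codewords on at most a $q^{-\gamma n/2}$ fraction of inputs.

\emph{Heavy codewords.} On the event of the first paragraph, $\sum_ih(z_i)\le L$ for every channel. So each channel has at most $L/h_0$ heavy codewords. Since $\sigma+3\gamma<\Theta$, this is at most $q^{(\Theta-\gamma)n}$ for large $n$. By Lemma~\ref{lem:cover}, the channel hits one of them on at most a $q^{-cn}$ fraction of inputs.

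Adding the two contributions gives $\epsilon_n$. \qed

\end{document}
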